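\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\let\eps=\varepsilon
\newcommand{\R}{\mathbb R}

\begin{document}
\title{On the necessity of singular hyperbolicity for statistical stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lorenz flow, statistical stability, singular hyperbolicity, periodic forcing.}
\subjclass{Primary 37C40, 37C10, 37D30}
\begin{abstract}
We prove that an ergodic SRB measure on an attractor which contracts three-dimensional volumes and has only hyperbolic equilibria is statistically stable in the $C^1$ topology if and only if the attractor is singular hyperbolic. For an arbitrary attractor we also determine which invariant measures are limits of attracting periodic solutions of $C^\infty$-small periodic forcings. These solutions can be made to attract nearly all of the basin. For the Lorenz equations, at any positive parameters, additive forcing suffices.
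\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Lorenz equations \cite{Lo}
\begin{equation}\label{LS}
\begin{cases}
\dot x=a(y-x)\\
\dot y=rx-y-xz\\
\dot z=xy-bz
\end{cases}\qquad a,r,b>0,
\end{equation}
are the standard example of a dissipative flow with unpredictable orbits. Lorenz proposed in \cite{Lo2} that tiny disturbances change the order of weather events but not their frequencies. The mathematical form of this proposal is statistical stability: the physical measures of nearby systems should be close to that of the given one.

At $(a,r,b)=(10,28,8/3)$ the system \eqref{LS} has an attractor of the type described in \cite{ABS,GW}, by Tucker's theorem \cite{Tu}. Such attractors are singular hyperbolic \cite{MPP} and carry a unique SRB measure \cite{APPV}. Their statistical stability was proved by Alves and Soufi \cite{AS} when the stable foliation is $C^2$, and by Bahsoun and Ruziboev \cite{BR} when it is $C^{1+\alpha}$. It is now known for all singular and sectional hyperbolic attractors \cite{Ar}; see also \cite{GYYZ}. In the opposite direction, instability has been established in particular classes, such as quadratic maps \cite{Th} and contracting Lorenz flows \cite{AK}. This leaves the question of which chaotic attractors are statistically stable.

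\bigskip

We answer this question in the $C^1$ topology, the one used in \cite{BR}, for attractors with hyperbolic equilibria that contract three-dimensional volumes. In dimension three the volume condition holds whenever the divergence is negative. Theorem \ref{main} says that an ergodic SRB measure on such an attractor is statistically stable \emph{only if} the attractor is singular hyperbolic. The closest earlier result is the theorem of Morales, Pacifico and Pujals \cite{MPP} that $C^1$ robustly transitive attractors in dimension three are singular hyperbolic. Its hypothesis concerns an open set of vector fields and rules out nearby sinks from the start. Ours is continuity at a single vector field, and it allows nearby sinks as long as they have the right statistics.

We then consider disturbances that depend on time, and here we work in the $C^\infty$ topology, in any dimension and without dissipation. Theorem \ref{forced} determines exactly which invariant measures are limits of attracting periodic solutions of small periodic forcings, and shows that these solutions can attract all but an arbitrarily small part of the basin. Suppression of chaos by periodic forcing has been observed numerically \cite{BrG,FZ}. It follows from Theorem \ref{forced} that an arbitrarily weak forcing can achieve it if and only if the attractor is not pseudohyperbolic. This is the analogue, for periodic forcing, of the ``P or Q'' conjecture of Gonchenko, Kazakov and Turaev \cite{GKT}. For \eqref{LS} it is enough to add a small periodic vector $u(t)$ to the right-hand side.

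\bigskip

Section \ref{setup} contains the definitions, the known perturbation lemmas that we use, and the statements. Section \ref{pf} contains the proofs.

\section{Setup and statement of main results}\label{setup}
\subsection{Attractors and their measures}
Let $X$ be a $C^\infty$ vector field on a closed Riemannian manifold $M$ of dimension $d\ge3$. We write $X^t$ for its flow, $f=X^1$, and $m$ for the volume. Fix an open set $U$ with $X^t(\overline U)\subset U$ for $t>0$, and let
$$\Lambda=\bigcap_{t\ge0}X^t(\overline U).$$
Everything below happens near $\overline U$, so the results apply equally to a bounded trapping region in $\R^d$.

We call $\Lambda$ an \emph{attractor} if $\Lambda=\omega(z)$ for some $z\in\Lambda$. We call it \emph{chain transitive} if it is connected and every point is chain recurrent for $f|_\Lambda$. In that case any two points are joined by $\delta$-pseudo-orbits of $f|_\Lambda$ for every $\delta>0$. The same then holds for $f\times f$ on $\Lambda\times\Lambda$, which is again connected and chain recurrent. An attractor is chain transitive, because a point recurrent for the flow is recurrent for $f$.

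All measures are probability measures, with the weak$^*$ topology. For a periodic orbit or equilibrium $\gamma$, the invariant measure on $\gamma$ is $\delta_\gamma$. For an invariant measure $\nu$ on $\Lambda$, let $\chi_1\ge\dots\ge\chi_d$ be the Lyapunov exponents, and put
\begin{equation}\label{Jk}
J_k(\nu)=\int(\chi_1+\dots+\chi_k)\,d\nu=\inf_{t>0}\frac1t\int\log\|\wedge^kDX^t\|\,d\nu .
\end{equation}
The ratio $J_k(\nu)/k$ is non-increasing in $k$. An ergodic measure is \emph{SRB} if $\chi_1>0$ and its conditional measures on unstable manifolds are absolutely continuous. Equivalently, its entropy is positive and equals the sum of its positive exponents \cite{LY}.

We say that $\Lambda$ \emph{contracts $3$-volumes} if $\|\wedge^3DX^t(x)\|\le Ce^{-ct}$ for $x\in\Lambda$ and $t\ge0$, with $c>0$. This holds for \eqref{LS} at all positive parameters. It implies $J_k<0$ for $k\ge3$. Since the flow direction has exponent zero, it also implies
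\begin{equation}\label{gap}
\chi_1>0\ \Longrightarrow\ \chi_2=0>\chi_3
\end{equation}
for every ergodic measure on $\Lambda$ which is not carried by an equilibrium.

\subsection{Dominated splittings}
An invariant splitting $E\oplus F$ over a compact invariant set is \emph{dominated} if, for some $C,c>0$,
$$\|DX^t|_{E_x}\|\,\|(DX^t|_{F_x})^{-1}\|\le Ce^{-ct}\qquad(t\ge0).$$
We require $F\neq0$ but allow $E=0$. The same definition applies to other linear cocycles. We use the following standard facts. Along an orbit there is at most one dominated splitting with given dimensions. The angle between the bundles is bounded below in terms of the constants. Domination with fixed constants passes to limits, and the bundles converge.

A compact invariant set is \emph{pseudohyperbolic} \cite{GKT} if it has a dominated splitting with $|\det DX^t|_F|\ge C^{-1}e^{ct}$ for $t\ge0$. It is \emph{singular hyperbolic} if moreover $\dim F=2$, the bundle $E$ is uniformly contracted, and its equilibria are hyperbolic. It need not contain an equilibrium.

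Let $k_0\in\{1,\dots,d\}$ be the least value of $\dim F$ among the dominated splittings over $\Lambda$, and set
$$J(\nu)=J_{k_0}(\nu)=\int\log|\det Df|_F|\,d\nu .$$
Since $J_k/k$ is non-increasing, $\Lambda$ is pseudohyperbolic if and only if $J(\nu)>0$ for every invariant measure $\nu$ on $\Lambda$.

\subsection{Perturbations}
A \emph{physical measure in $U$} of a vector field $Y$ is a measure which is the limit of $\frac1T\int_0^T\delta_{Y^t(x)}dt$ for a set of $x\in U$ of positive volume. For example, a periodic sink $\gamma$ meeting $U$ gives the physical measure $\delta_\gamma$. We call an invariant measure $\mu$ of $X$ \emph{statistically stable} if $\mu_n\to\mu$ whenever the $\mu_n$ are physical measures in $U$ of $C^\infty$ vector fields $Y_n$ converging to $X$ in the $C^1$ topology.

A \emph{forcing} is a $C^\infty$ time-dependent vector field $u$, and the forced equation is
$$\dot x=X(x)+u(t,x).$$
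We write $\|u\|_\ell$ for the $C^\ell$ norm in $(t,x)$. Given a neighbourhood $V$ of $\Lambda$, the solutions starting in $\overline U$ stay in $V$ after a fixed time, provided $\|u\|_0$ is small.

An invariant measure $\nu$ on $\Lambda$ \emph{can be entrained} if for all $\ell\ge1$, $\eps>0$ and every neighbourhood $\mathcal N$ of $\nu$ there is a time-periodic forcing with $\|u\|_\ell<\eps$ having an exponentially attracting periodic solution such that
\begin{itemize}
\item the time distribution of this solution belongs to $\mathcal N$;
\item it attracts all initial conditions in $U$ outside a set of volume less than $\eps$.
\end{itemize}

\subsection{Known results}\label{known}
A \emph{periodic cocycle} of period $n$ is a family of isomorphisms $A_j:V_j\to V_{j+1}$, $j\in\mathbb Z/n$, between Euclidean spaces. It is \emph{bounded by $K$} if $\|A_j^{\pm1}\|\le K$. Its \emph{exponents} are the numbers $\frac1n\log|\lambda|$, where $\lambda$ runs over the eigenvalues of $A_{n-1}\cdots A_0$. An invariant splitting $E\oplus F$ is \emph{$N$-dominated} if $\|A^N|_E\|\,\|(A^N|_F)^{-1}\|\le\frac12$ for every product $A^N$ of $N$ consecutive maps.

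For a unit vector $e\in T_xM$ put $\mathsf N_e=T_xM/\R e$. The derivative $DX^t$ induces a flow $e\mapsto e_t$ on unit vectors and maps $\psi_t:\mathsf N_e\to\mathsf N_{e_t}$. This is the extended linear Poincar\'e flow of \cite{LGW}. For $e=X(x)/|X(x)|$ it is the usual linear Poincar\'e flow.

\begin{enumerate}
\item[a)] \emph{Equalising exponents} (\cite{BGV}; see also \cite{BB}). Given the dimension, $K$ and $\eps$, there are $N$ and $n_0$ with the following property. A periodic cocycle bounded by $K$, of period at least $n_0$ and without an $N$-dominated splitting with $E\ne0$, has an $\eps$-perturbation whose exponents are all equal.

\item[b)] \emph{Franks' lemma for flows} (\cite[Appendix]{BGV}, \cite{GY}). For every $C^1$ neighbourhood $\mathcal U$ of $X$ there are a neighbourhood $\mathcal U'$ and $\eps>0$ with the following property. Cut a periodic orbit $\gamma$ of $Y\in\mathcal U'$ into arcs of duration in $[1,2]$. Then every $\eps$-perturbation of the linear Poincar\'e maps of these arcs is realised by a vector field in $\mathcal U$ equal to $Y$ on $\gamma$.

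\item[c)] \emph{Ergodic closing lemma} (\cite{Ma,W1}). Every ergodic measure of $X$ not carried by an equilibrium is a limit of measures $\delta_{\gamma_n}$, where $\gamma_n$ is a periodic orbit of $Y_n$ and $Y_n\to X$ in $C^1$.

\item[d)] \emph{Connecting lemma} (\cite{Ha,WX,W2}). Let $p$ be neither an equilibrium nor periodic, and let $\mathcal U$ be a $C^1$ neighbourhood of $X$. There are $\rho>1$, $L>0$ and a neighbourhood $\mathcal U'$ of $X$ such that the following holds for all small $\delta$. Put $\Delta=\bigcup_{0\le t\le L}B(X^tp,\delta)$, and let $Y\in\mathcal U'$ equal $X$ near $\overline\Delta$. If $x,y\notin\Delta$, and the forward $Y$-orbit of $x$ and the backward $Y$-orbit of $y$ meet $B(p,\delta/\rho)$, then some vector field in $\mathcal U$, equal to $Y$ outside $\Delta$, has $y$ on the forward orbit of $x$.

\item[e)] \emph{Katok's theorem for flows with equilibria} (\cite{LLL}; see \cite[Theorem 2.23]{CWYZ}). If an ergodic measure is not carried by an equilibrium and has only one zero exponent, then its support lies in the homoclinic class of a hyperbolic periodic orbit.

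\item[f)] A singular hyperbolic attractor carries a unique SRB measure \cite{APPV,LeY}. The metric entropy of a $C^\infty$ map is an upper semicontinuous function of the invariant measure \cite{N}.
\end{enumerate}

\subsection{Statement of the main results}

\begin{theorem}\label{main}
Let $\Lambda$ be an attractor which contracts $3$-volumes and whose equilibria are hyperbolic. Let $\mu$ be an ergodic SRB measure on $\Lambda$. Then $\mu$ is statistically stable if and only if $\Lambda$ is singular hyperbolic. More precisely:
\begin{enumerate}
\item[1)] If $\Lambda$ is not singular hyperbolic, there are $C^\infty$ vector fields $Y_n$, converging to $X$ in the $C^1$ topology, with periodic sinks $\gamma_n$ meeting $U$ such that $\delta_{\gamma_n}$ converges to a measure different from $\mu$.
\item[2)] If $\Lambda$ is not singular hyperbolic, some invariant measure different from $\mu$ can be entrained.
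\item[3)] If $\Lambda$ is singular hyperbolic, then for every continuous $\varphi$ and every $\eta>0$ there is $\eps>0$ with the following property. For every forcing with $\sup_t\|u(t,\cdot)\|_{C^1}<\eps$ and almost every initial condition in $U$,
$$\limsup_{T\to\infty}\Big|\frac1T\int_0^T\varphi(x(t))\,dt-\int\varphi\,d\mu\Big|\le\eta .$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{forced}
Let $\Lambda$ be chain transitive. An invariant measure $\nu$ on $\Lambda$ can be entrained if and only if $J(\nu)\le0$. For the Lorenz equations \eqref{LS}, with any $a,r,b>0$, the forcing can be chosen to depend on time only.
\end{theorem}

\begin{corollary}
Let $\Lambda$ be chain transitive. Some invariant measure on $\Lambda$ can be entrained if and only if $\Lambda$ is not pseudohyperbolic. If $\operatorname{div}X\le0$ on $\Lambda$ and there is no dominated splitting with $E\neq0$, then every invariant measure on $\Lambda$ can be entrained.
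\end{corollary}

\begin{remark}
The equivalence in Theorem \ref{main} follows from 1) and from 3) applied to $u=Y_n-X$. For autonomous perturbations, the stability of singular hyperbolic attractors is known \cite{Ar}. Our proof of 3) adapts the volume estimate of \cite{CCE,GYYZ} to time-dependent maps. The new statements are 1), 2) and Theorem \ref{forced}.

Creating sinks from a lack of domination goes back to Pliss and Ma\~n\'e \cite{Ma} and to \cite{BDP,BGV}. Its use together with periodic approximation of measures appears in \cite{ABC,BB}. The study of equilibria through homoclinic loops follows \cite{MPP,LGW}. Time-dependent perturbations were used by Franks \cite{Fr} in the setting of structural stability.
\end{remark}

\begin{remark}
The autonomous perturbations in 1) are small only in the $C^1$ topology, and we do not estimate the basins of their sinks. We prove no converse for autonomous $C^\ell$ perturbations with $\ell\ge2$, and we do not settle the conjecture of \cite{GKT} in its autonomous form. In Theorem \ref{forced} the period of the forcing is not bounded as $\eps\to0$.
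\end{remark}

\section{Proofs}\label{pf}
\subsection{Two lemmas on cocycles}
For an invariant subbundle $F$ of a periodic cocycle, let $j(F)$ be the sum of the exponents on $F$.

\begin{lemma}\label{cocycle}
Let $A^{(n)}$ be periodic cocycles of the same dimension, bounded by $K$, with periods tending to infinity. After passing to a subsequence, there are $k,N\ge1$, $N$-dominated splittings $E_n\oplus F_n$ of $A^{(n)}$ with $\dim F_n=k$, and cocycles $B^{(n)}$ preserving these splittings, such that:
\begin{itemize}
\item $\max_j\|B^{(n)}_j-A^{(n)}_j\|\to0$;
\item $B_j^{(n)}=A_j^{(n)}$ on $E_n$, and $B_j^{(n)}$ and $A_j^{(n)}$ have the same determinant;
\item all exponents of $B^{(n)}$ on $F_n$ equal $j(F_n)/k$, and those on $E_n$ are at most $j(F_n)/k-(\log2)/N$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $k$ be the least integer such that, for some $N$, infinitely many $A^{(n)}$ have an $N$-dominated splitting with $\dim F_n=k$. It exists because $E_n=0$ is allowed. Pass to this subsequence.

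If $F_n=G_n\oplus H_n$ is $N'$-dominated with $G_n\ne0$, then $(E_n\oplus G_n)\oplus H_n$ is $N''$-dominated, with $N''$ depending only on $N,N',K$. By minimality of $k$, for each $N'$ this happens for only finitely many $n$. So a) gives perturbations of $A^{(n)}|_{F_n}$, of size tending to zero, with equal exponents. Multiply each map by a scalar close to $1$ to restore its determinant, and extend it by $A^{(n)}$ on $E_n$. The perturbation remains small because the angle between $E_n$ and $F_n$ is bounded below.

By domination, every exponent on $E_n$ is smaller by at least $(\log2)/N$ than every exponent of $A^{(n)}|_{F_n}$. It is therefore smaller by the same amount than their mean $j(F_n)/k$.
\end{proof}

\begin{lemma}\label{criterion}
Assume that $\Lambda$ contracts $3$-volumes and that its equilibria are hyperbolic. Let $K\subset\Lambda$ be compact and invariant, and let $\pi:B\to K$ be a factor map from a flow on a compact metric space. Let $V(e)\subset T_{\pi e}M$, $e\in B$, be a continuous invariant field of planes. Suppose that for every ergodic measure on $B$ the exponents on $V$ are the exponents $\chi_1,\chi_2$ of its projection, and that
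$$\chi_1+\chi_2>0,\qquad\chi_2>\chi_3 .$$
Then $K$ is singular hyperbolic.
\end{lemma}
\begin{proof}
With respect to $V\oplus V^\perp$, write the lift of $Df$ as $\left(\begin{smallmatrix}A&C\\0&D\end{smallmatrix}\right)$, and use superscripts for products along orbits. The sequences
$$\log\big(\|D^n\|\,\|(A^n)^{-1}\|\big),\qquad\log\|D^n\|,\qquad-\log|\det A^n|$$
are continuous and subadditive. For every ergodic measure their growth rates are $\chi_3-\chi_2$, $\chi_3$ and $-\chi_1-\chi_2$. All three are negative, the second because $J_3<0$. By the semi-uniform subadditive ergodic theorem \cite{SS}, the three sequences are bounded above by $C'-cn$ uniformly on $B$, for some $c>0$.

Hence the series
$$G(e)=-\sum_{n\ge0}(A^{n+1}(e))^{-1}C(e_n)D^n(e)$$
converges uniformly, where $e_n$ is the image of $e$ at time $n$. The graph of $G$ is a continuous invariant complement of $V$, which is contracted and dominated by $V$. By uniqueness of dominated splittings along an orbit, this splitting is invariant under the flow and depends only on $\pi e$. It therefore descends to $K$.
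\end{proof}

\subsection{Entrainment by periodic forcing}
In this subsection $\Lambda$ is chain transitive. Fix $\ell\ge1$ and a small $\eps>0$. A \emph{step} is the time-one map of a forcing with $\|u\|_\ell<\eps$ which vanishes for $t$ near $0$ and $1$. In the \emph{additive case}, $X$ is the Lorenz vector field and we allow only forcings that depend on $t$ alone. A \emph{word} is a finite composition of steps. Every word is the period map of a periodic forcing with $\|u\|_\ell<\eps$. Steps are uniformly Lipschitz and send $\overline U$ into $U$. Nearby tangent spaces are identified by parallel transport.

\subsubsection{Local control}
\begin{lemma}\label{control}
\begin{enumerate}
\item[(i)] There is $\delta>0$ with the following property. Let $x\in\overline U$, $d(fx,y)<\delta$ and $\|L-Df(x)\|<\delta$. In the additive case assume also $\det L=\det Df(x)$. Then some step $g$ has $g(x)=y$ and $Dg(x)=L$.
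\item[(ii)] For every $\rho>0$ there is $\delta>0$ with the following property. Let $x,x'\in\overline U$ with $d(x,x')\ge\rho$, and let $d(fx,y)<\delta$ and $d(fx',y')<\delta$. Then some step $g$ has $g(x)=y$ and $g(x')=y'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a smooth function $\beta:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$.

\emph{General forcing.} In a chart centred at $fx$ put $h_s(v)=v+s\zeta(v)(v_0+Hv)$, where $\zeta$ is a fixed bump function equal to $1$ near $0$. Choose the small vector $v_0$ and the small matrix $H$ so that $g=h_1\circ f$ has the value and derivative required in (i). The isotopy $X^{t-1}\circ h_{\beta(t)}\circ f$ is generated by $X+u$, where $u$ vanishes for $t$ near $0$ and $1$ and $\|u\|_\ell=O(\delta)$. For (ii), use two such bumps with disjoint supports, of a size depending only on $\rho$.

\emph{Additive forcing.} For a smooth curve $c:[0,1]\to\R^3$, let $\Phi(t)$ be the fundamental matrix of $\dot v=DX(c(t))v$, and put $\mathcal E(c)=\Phi(1)$. This matrix belongs to $\mathcal S=\{L:\det L=e^{-a-1-b}\}$. Let $\mathcal D=C_c^\infty((0,1),\R^3)$. We claim that there are arbitrarily $C^{\ell+1}$-small $\xi_0\in\mathcal D$ such that
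\begin{equation}\label{regular}
\mathcal E(c+\xi_0)=\mathcal E(c)\quad\text{and}\quad\xi\mapsto\mathcal E(c+\xi)\in\mathcal S\text{ is a submersion at }\xi_0 .
\end{equation}

Write $c=(c_1,c_2,c_3)$, and let $E_{ij}$ be the elementary matrices. Then
$$A:=DX(c)=\begin{pmatrix}-a&a&0\\ r-c_3&-1&-c_1\\ c_2&c_1&-b\end{pmatrix},$$
and $DX(c+\xi)=A+H(\xi)$ with $H(\xi)=\xi_1(E_{32}-E_{23})+\xi_2E_{31}-\xi_3E_{21}$. The derivative of $\mathcal E$ at $c$ is
$$\xi\mapsto\Phi(1)\int_0^1\Phi^{-1}H(\xi)\Phi\,dt.$$
Suppose it is not onto. Then there is a traceless $Q_0\ne0$ such that $Q(t)=\Phi(t)Q_0\Phi(t)^{-1}$ satisfies $\tr(Q(t)H(v))=0$ for all $t$ and all $v\in\R^3$. That is,
$$Q_{12}=Q_{13}=0,\qquad Q_{23}=Q_{32}.$$
We now read off the entries of $\dot Q=AQ-QA$.
\begin{itemize}
\item The entries $(1,2)$ and $(1,3)$ give $Q_{11}=Q_{22}$ and $Q_{23}=0$.
\item The entries $(1,1)$ and $(2,2)$ give $\dot Q_{11}=aQ_{21}=-\dot Q_{22}$. So $Q_{21}=0$, and the diagonal of $Q$ is a constant $(q,q,-2q)$.
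\item The entries $(2,3)$, $(3,2)$ and $(3,1)$ give in turn $qc_1=0$, $Q_{31}=0$ and $qc_2=0$.
\end{itemize}
Since $Q\ne0$ we have $q\ne0$, so $c$ lies on the $z$-axis. For every other curve, \eqref{regular} holds with $\xi_0=0$.

For a curve on the $z$-axis we use Coron's return method \cite{Co}. If $\xi=(0,\xi_2,0)$, the equations for $v_1,v_2$ involve neither $\xi_2$ nor $v_3$, and $\dot v_3=-bv_3+\xi_2v_1$. Thus $\mathcal E(c+\xi)-\mathcal E(c)$ is a linear function of $\xi_2$ with finite-dimensional range. Take a small non-zero $\xi_0$ in its kernel. The curve $c+\xi_0$ leaves the axis, and this proves the claim.

By the implicit function theorem, if $c'$ is close to $c$ and $L\in\mathcal S$ is close to $\mathcal E(c)$, then $\mathcal E(c'+\xi)=L$ for some $\xi\in\mathcal D$ of prescribed small $C^{\ell+1}$ norm. The closeness required is uniform over the compact family of curves
$$c(t)=\tfrac12(X^tx+X^tx'),\qquad x,x'\in\overline U .$$

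Since $X$ is quadratic, there is a quadratic map $R$ with
\begin{equation}\label{quad}
X(c\pm\tfrac12v)=X(c)+R(v)\pm\tfrac12DX(c)v .
\end{equation}
In particular $\mathcal E(c)(x'-x)=fx'-fx$. In case (i) put $x'=x$ and $y'=y$, so that $\mathcal E(c)=Df(x)$. In case (ii) the length of $fx'-fx$ is bounded below, so we can choose $L\in\mathcal S$ close to $\mathcal E(c)$ with $L(x'-x)=y'-y$. In both cases set
$$c^*(t)=\tfrac12(X^{t-1}y+X^{t-1}y'),\qquad\tilde c=(1-\beta)c+\beta c^*+\xi,$$
where $\xi\in\mathcal D$ is small and $\mathcal E(\tilde c)=L$. Let $v$ solve $\dot v=DX(\tilde c)v$ with $v(0)=x'-x$, and define
$$u(t)=\dot{\tilde c}-X(\tilde c)-R(v).$$
By \eqref{quad}, the curves $\tilde c\pm\frac12v$ solve the forced equation. They join $x'$ to $y'$ and $x$ to $y$. Near $t=0$ and $t=1$ they are orbits of $X$, by uniqueness for the linear equation, so $u$ vanishes there. Finally, $\|u\|_\ell<\eps$ when $\delta$ and $\xi$ are small. In case (i) we have $v=0$ and $Dg(x)=\mathcal E(\tilde c)=L$.
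\end{proof}

\subsubsection{An attracting solution with prescribed statistics}
\begin{lemma}\label{sink}
Suppose $J(\nu)\le0$. There is a word $S$ with a hyperbolic attracting fixed point $p\in\Lambda$ such that the empirical measure of the successive images of $p$ under the steps of $S$ is arbitrarily close to $\nu$.
\end{lemma}
\begin{proof}
Approximate $\nu$ by a finite convex combination of $f$-ergodic measures. Join long orbit segments that are typical for them by pseudo-orbits, one of which makes a fine tour of $\Lambda$. This gives periodic $\frac1n$-pseudo-orbits $(x^{(n)}_j)$ which are $\frac1n$-dense in $\Lambda$, whose periods tend to infinity, and whose empirical measures tend to $\nu$.

Apply Lemma \ref{cocycle} to the cocycles $Df(x_j^{(n)})$. The splittings $E_n\oplus F_n$ converge to a dominated splitting over $\Lambda$. Hence $k\ge k_0$ and
$$\lim_{n\to\infty}\frac{j(F_n)}k=\frac{J_k(\nu)}k\le\frac{J(\nu)}{k_0}\le0 .$$

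Fix a small $\theta>0$. If $k<d$, multiply $B_j^{(n)}$ by $e^{-\theta}$ on $F_n$ and by $e^{\theta k/(d-k)}$ on $E_n$. This preserves determinants. If $\theta k/(d-k)<(\log2)/N$, it makes all exponents negative for large $n$. If $k=d$, multiply by $e^{-\theta}$ in the general case. In the additive case with $k=d$ no change is needed, since $j(F_n)=-a-1-b<0$.

For small $\theta$ and large $n$, Lemma \ref{control}(i) gives steps that send $x_j^{(n)}$ to $x^{(n)}_{j+1}$ and have these linear maps as derivatives. Their composition is $S$.
\end{proof}

\subsubsection{Capturing the volume}
Let $\mathcal B$ be the basin of $p$ for $S$. It is an open set. The next argument merges points in pairs, as one does for synchronising automata.

\begin{lemma}\label{capture}
The supremum of $m(U\cap W^{-1}\mathcal B)$ over the words $W$ with $W(p)=p$ is $m(U)$.
\end{lemma}
\begin{proof}
We first show that for each $y\in\overline U$ some word $W$ has $W(p)=p$ and $W(y)\in\mathcal B$. By chain transitivity, compactness and Lemma \ref{control}(i), every $x\in\Lambda$ is sent to $p$ by a word of bounded length. Since steps are uniformly Lipschitz, there is $\rho>0$, independent of $x$, such that this word sends $B(x,\rho)$ into $\mathcal B$.

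Take $\delta$ from Lemma \ref{control}(ii). There is a $\delta$-pseudo-orbit of $f\times f$ from $(p,y)$ to $(p,p)$ in $\Lambda\times\overline U$: follow the true orbit until it is close to $\Lambda\times\Lambda$, and then use chain transitivity of the product. Realise this pseudo-orbit by steps until the two coordinates are first at distance less than $\rho$. Then apply the word that sends the first coordinate to $p$. The resulting word is the required $W$.

By compactness there are words $W_1,\dots,W_I$ fixing $p$ with $\overline U\subset\bigcup_iW_i^{-1}\mathcal B$. Let $\alpha$ be the supremum in the statement. Choose a word $W$ fixing $p$ and a compact set $Z\subset U\cap W^{-1}\mathcal B$ with $m(Z)$ close to $\alpha$.

For large $n$, the set $S^nW(Z)$ is so close to $p$ that $W_iS^nW(Z)\subset\mathcal B$ for every $i$. For at least one $i$, the word $W_iS^nW$ also sends into $\mathcal B$ a subset of $U\setminus Z$ of volume at least $m(U\setminus Z)/I$. Letting $m(Z)\to\alpha$, we obtain $\alpha\ge\alpha+(m(U)-\alpha)/I$. Hence $\alpha=m(U)$.
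\end{proof}

\begin{proof}[Proof of Theorem \ref{forced}]
Suppose $J(\nu)\le0$, and let $\mathcal N$ be an open neighbourhood of $\nu$. During a step a solution stays $O(\eps)$-close to an orbit of $X$, and $\nu$ is invariant under the flow. So, after decreasing $\eps$, Lemma \ref{sink} gives a word $S$ whose periodic solution through $p$ has time distribution in $\mathcal N$.

By Lemma \ref{capture} there are a word $W$ fixing $p$ and a compact set $Z\subset U\cap W^{-1}\mathcal B$ with $m(U\setminus Z)<\eps$. We may assume that $Z$ contains a neighbourhood of $p$. On $Z$, the words $S^nW$ converge uniformly to the constant $p$, and their derivatives converge uniformly to zero. For large $n$, therefore, $p$ is a hyperbolic attracting fixed point of $S^nW$ whose basin contains $Z$. The time distribution of the corresponding solution tends to the one for $S$. Thus $\nu$ can be entrained.

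Conversely, suppose that $\nu$ can be entrained. Take forcings with $\|u_n\|_1\to0$ and attracting periodic solutions whose distributions tend to $\nu$. These solutions lie in shrinking neighbourhoods of $\Lambda$. Extend the dominating bundle $F$ of dimension $k_0$ continuously to such a neighbourhood. By invariance of thin cones around $F$, the images of $F$ under the linearised forced equation stay $o(1)$-close to $F$ at all positive times. Their $k_0$-volume therefore grows at the exponential rate $J(\nu)+o(1)$. This rate is negative for an attracting solution, so $J(\nu)\le0$.
\end{proof}

\subsection{From statistical stability to singular hyperbolicity}
From now on we assume the hypotheses of Theorem \ref{main}, and we put $K=\supp\mu$. By \eqref{gap} and e), $K$ lies in the homoclinic class of a hyperbolic periodic orbit $P$. This class is transitive and meets $U$, so it lies in $\Lambda$. Since $\mu$ has positive entropy, $\delta_P\ne\mu$.

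\begin{proof}[Proof of 2) of Theorem \ref{main}]
Suppose that no measure other than $\mu$ can be entrained. By Theorem \ref{forced}, $J(\nu)>0$ for all $\nu\ne\mu$. Taking $\nu=\delta_P$ gives $k_0\le2$. Then $J(\mu)>0$ as well, by \eqref{gap}. So the volume on the dominating bundle $F$ of dimension $k_0$ is uniformly expanded.

If $k_0=2$, apply Lemma \ref{criterion} with $V=F$. If $k_0=1$, then $X(x)\in E_x$ on $\Lambda$, because $|X|$ is bounded. An equilibrium $\sigma\in\Lambda$ would have a strong unstable curve tangent to $F_\sigma$ and contained in $\Lambda$. The field $X$ is tangent to this curve, which contradicts the continuity of $E$. So $\Lambda$ has no equilibrium, and by \eqref{gap} Lemma \ref{criterion} applies with $V=F\oplus\R X$. In both cases $\Lambda$ is singular hyperbolic.
\end{proof}

To prove 1), we assume that its conclusion fails and show that $\Lambda$ is singular hyperbolic. Hyperbolic sinks persist when a vector field is smoothed, so the assumption reads:
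\begin{enumerate}
\item[(H)] If $Y_n\to X$ in $C^1$ and $\gamma_n$ is a hyperbolic periodic sink of $Y_n$ meeting $U$, then $\delta_{\gamma_n}\to\mu$.
\end{enumerate}

\subsubsection{Periodic orbits whose statistics differ from $\mu$}
\begin{lemma}\label{periodic}
Let $Y_n\to X$ in $C^1$. Let $\gamma_n$ be periodic orbits of $Y_n$ meeting $U$, with periods tending to infinity and with $\delta_{\gamma_n}\to\nu\ne\mu$. Let $\Omega$ be the set of unit vectors of the form $\lim Y_n(x_n)/|Y_n(x_n)|$, $x_n\in\gamma_n$. Then $J_2(\nu)>0$, and over $\Omega$ the flow $\psi_t$ has a dominated splitting $\mathsf N^s\oplus\mathsf N^u$ with $\dim\mathsf N^u=1$.
\end{lemma}
\begin{proof}
The measure $\nu$ is $X$-invariant and carried by $\Lambda$. Cut $\gamma_n$ into arcs of duration in $[1,2]$, and apply Lemma \ref{cocycle} to their linear Poincar\'e maps. Passing to a subsequence can only enlarge $\Omega$.

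Suppose $\liminf j(F_n)\le0$. Along a further subsequence, we can multiply $B^{(n)}$ by scalars tending to $1$ so that all its exponents become negative. By b), $\gamma_n$ then becomes a sink of a vector field tending to $X$, and $\delta_{\gamma_n}$ is unchanged. This contradicts (H). Hence $j(F_n)\ge c>0$ for large $n$.

Adding the flow direction, we see that the sum of the $k+1$ largest Lyapunov exponents of $\gamma_n$ is at least $c/2$. The infimum in \eqref{Jk} is upper semicontinuous in the vector field and the measure, so $J_{k+1}(\nu)>0$. Contraction of $3$-volumes forces $k=1$. The splittings $E_n\oplus F_n$ extend along $\gamma_n$ with uniform constants of domination, and so they pass to the limit over $\Omega$.
\end{proof}

\subsubsection{The equilibria}
\begin{lemma}\label{equilibria}
Let $\sigma\in\Lambda$ be an equilibrium, and let $\lambda_1\ge\dots\ge\lambda_d$ be the real parts of the eigenvalues of $A=DX(\sigma)$. Then
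$$\lambda_1>0>\lambda_2>\lambda_3,\qquad\lambda_1+\lambda_2>0 .$$
Moreover, the strong stable manifold $W^{ss}(\sigma)$ corresponding to $\lambda_3,\dots,\lambda_d$ meets $\Lambda$ only at $\sigma$.
\end{lemma}
\begin{proof}
A dense forward orbit of $\Lambda$ comes arbitrarily close to $\sigma$ and leaves again. So $\sigma$ is a saddle and $W^s(\sigma)\cap\Lambda\ne\{\sigma\}$. Also $W^u(\sigma)\subset\Lambda$, because $\Lambda$ is attracting.

Let $G^u$ be the sum of the generalised eigenspaces with real part $\lambda_1$, and let $W^+$ be the strong unstable manifold tangent to it. Let $\lambda$ be one of the negative numbers $\lambda_i$. Let $G^s$ be the sum of the generalised eigenspaces with real part at most $\lambda$, and let $W^-$ be the strong stable manifold tangent to it. We prove that
\begin{equation}\label{claim}
W^-\cap\Lambda\ne\{\sigma\}\quad\Longrightarrow\quad\lambda=\lambda_2>\lambda_3\ \text{ and }\ \lambda_1+\lambda_2>0 .
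\end{equation}
The lemma follows by applying \eqref{claim} first to $W^-=W^s(\sigma)$ and then to $\lambda=\lambda_3$.

\emph{Step 1: a homoclinic loop.} Take $p\in W^+\setminus\{\sigma\}$ and $q\in(W^-\cap\Lambda)\setminus\{\sigma\}$. In any $C^1$ neighbourhood $\mathcal U$ of $X$ we find a vector field $Y$, equal to $X$ near $\sigma$, with a homoclinic orbit that leaves $\sigma$ along $W^+$ and returns along $W^-$. If $p$ and $q$ lie on one orbit, take $Y=X$.

Otherwise, take the constants $\rho,L$ and the neighbourhood $\mathcal U'$ of d) for $(q,\mathcal U)$, and then the constants of d) for $(p,\mathcal U')$. Put $x=X^{-1}p$ and $y=X^{L+1}q$. For small $\delta$, the two tubes have disjoint closures. They avoid $\sigma$, the backward orbit of $x$ and the forward orbit of $y$, and the tube at $p$ avoids the arc from $q$ to $y$.

The dense orbit visits the small ball at $p$, and later a point $w$ of the small ball at $q$. Applying d) at $p$, we obtain a vector field in $\mathcal U'$ for which $w$ lies on the forward orbit of $x$. Applying d) at $q$ to this vector field, we join $x$ to $y$. This gives $Y$.

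\emph{Step 2: periodic orbits near the loop.} Choose coordinates at $\sigma$, tangent to the identity, in which $W^+$ and $W^-$ are locally $G^u$ and $G^s$. Replace $Y(v)$ by $Y(v)+\zeta(v/\tau)(Av-Y(v))$, where $\zeta$ is a bump function equal to $1$ near $0$. As $\tau\to0$ this change tends to zero in $C^1$. It keeps $G^u$ and $G^s$ locally invariant, with $\sigma$ repelling in the first and attracting in the second. So the loop survives, and $Y$ is now linear in a ball around $\sigma$.

Take points $p'\in G^u$ and $q'\in G^s$ of the loop, deep inside this ball. The orbit segment
$$e^{tA}q'+e^{(t-T)A}p',\qquad0\le t\le T,$$
stays in the ball, and its endpoints tend to $q'$ and $p'$ as $T\to\infty$. Fix two small flow boxes on the loop, one before $q'$ and one after $p'$, disjoint from the part of the loop running from $q'$ through $\sigma$ to $p'$. Perturbations in these boxes, of $C^1$ size tending to zero, join the segment to the rest of the loop. This produces a periodic orbit which spends a bounded time outside the segment. Its invariant measure tends to $\delta_\sigma$ as $T\to\infty$.

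The velocity along the segment lies in $G^s\oplus G^u$. At some point its two components have equal length, and this point tends to $\sigma$ as $T\to\infty$. A diagonal choice now gives a sequence as in Lemma \ref{periodic}, with $\nu=\delta_\sigma\ne\mu$, for which $\Omega$ contains a vector
$$e=v^s+v^u\in T_\sigma M,\qquad v^s\in G^s\setminus\{0\},\quad v^u\in G^u\setminus\{0\}.$$
Thus $\lambda_1+\lambda_2>0$, and $\psi_t$ has a dominated splitting with $\dim\mathsf N^u=1$ along the orbit of $e$.

\emph{Step 3: the spectrum.} Let $n\in\mathsf N_e$ be the class of $v^u$. Since $G^s$ and $G^u$ are at a positive angle, $|\psi_tn|$ is comparable to $\min(|e^{tA}v^s|,|e^{tA}v^u|)$. Therefore
$$\lim_{t\to-\infty}\frac1t\log|\psi_tn|=\lambda_1,\qquad\lim_{t\to+\infty}\frac1t\log|\psi_tn|\le\lambda .$$
No vector of $\mathsf N_e$ decays backwards at an exponential rate larger than $\lambda_1$, because $\|\psi_t\|\le\|e^{tA}\|$ over $\sigma$. If $n\notin\mathsf N^u_e$, domination would force $\mathsf N^u_e$ to do so. Hence $n$ spans $\mathsf N^u_e$.

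The cocycle $e^{tA}$ is Lyapunov regular and $e$ has forward exponent $\lambda_1$. So the forward exponents on the quotient $\mathsf N_e$ are $\lambda_2,\dots,\lambda_d$. By domination, the largest of them is simple and is the exponent of $n$. Thus $\lambda_3<\lambda_2\le\lambda$. Since $\lambda$ is one of $\lambda_2,\dots,\lambda_d$, this proves \eqref{claim}.
\end{proof}

\subsubsection{The support of $\mu$}
\begin{proposition}\label{support}
The set $K$ is singular hyperbolic.
\end{proposition}
\begin{proof}
Let $B$ be the closure of $\{X(x)/|X(x)|:x\in K,\ X(x)\ne0\}$. It projects onto $K$, because $\mu$ gives no mass to equilibria.

The homoclinic class of $P$ contains $K$, and so it is not reduced to $P$. Any finite set of transverse homoclinic orbits of $P$ lies in a horseshoe containing $P$. Hence there are periodic orbits $\gamma_n$ of $X$ which pass within $1/n$ of every point of $K$, and which wind so many times around $P$ that $\delta_{\gamma_n}\to\delta_P\ne\mu$. Lemma \ref{periodic} gives a dominated splitting $\mathsf N^s\oplus\mathsf N^u$ over $B$. Let $V(e)$ be the plane containing $e$ whose image in $\mathsf N_e$ is $\mathsf N^u_e$. We check the hypotheses of Lemma \ref{criterion} for an ergodic measure $\hat\nu$ on $B$ with projection $\nu$.

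Suppose first that $\nu$ is not carried by an equilibrium. Then $\chi_1(\nu)>0$, as the following three cases show.
\begin{itemize}
\item If $\nu=\mu$, this holds by assumption.
\item If $\nu$ is periodic and $\chi_1=0$, an arbitrarily small perturbation turns its orbit into a hyperbolic sink. This contradicts (H).
\item Otherwise, c) gives periodic orbits whose measures tend to $\nu$, and their periods must tend to infinity. Lemma \ref{periodic} gives $J_2(\nu)>0$, and hence $\chi_1>0$.
\end{itemize}
By \eqref{gap}, $\chi_2=0>\chi_3$. By domination, $\mathsf N^u$ has exponent $\chi_1$. So the exponents on $V$ are $\chi_1$ and $\chi_2$, as required.

Now let $\nu=\delta_\sigma$, and let $G^{ss}=T_\sigma W^{ss}(\sigma)$. We claim that $B\cap G^{ss}=\emptyset$. Otherwise there are regular points $x_n\in K$ tending to $\sigma$ whose flow directions approach $G^{ss}$. In a chart we have $X(v)=Av+o(|v|)$, with $A$ invertible and preserving $G^{ss}$. So the directions $x_n/|x_n|$ also approach $G^{ss}$.

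Fix $\kappa$ with $|\lambda_2|<\kappa<|\lambda_3|$. In a small ball, a suitable closed cone around $G^{ss}$ is invariant under the backward flow, and in this cone the $G^{ss}$-component grows backwards at a rate at least $\kappa$. Let $q_n$ be the point where the backward orbit of $x_n$ first leaves the ball. Any limit of the $q_n$ is a point of $\Lambda\setminus\{\sigma\}$ whose forward orbit tends to $\sigma$ at a rate at least $\kappa$. It lies in $W^{ss}(\sigma)$, contrary to Lemma \ref{equilibria}. This proves the claim.

Let $e^1,e^2$ be unit eigenvectors for $\lambda_1,\lambda_2$. Every direction outside $G^{ss}$ converges in forward time to $\pm e^1$ or $\pm e^2$. So $\hat\nu$ is the Dirac mass at one of these four vectors. At each of them, domination gives $V=\R e^1\oplus\R e^2$. The required inequalities are then those of Lemma \ref{equilibria}.
\end{proof}

\begin{proof}[Proof of 1) of Theorem \ref{main}]
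By Proposition \ref{support}, it remains to show that $\Lambda=K$. The conditional densities of $\mu$ on unstable manifolds are positive \cite{LY}, so $K$ contains the local unstable curve of a typical point $x$. Flowing this curve for a short time gives a surface $D\subset K$ with $T_xD=F_x$.

The local strong stable manifolds of the points of $D$ form a continuous family of $(d-2)$-discs tangent to $E$ at their centres. Their union contains a neighbourhood of $x$. A dense forward orbit of $\Lambda$ enters this neighbourhood, and so it is asymptotic to an orbit in $K$. Its $\omega$-limit set $\Lambda$ is therefore contained in $K$.
\end{proof}

\subsection{From singular hyperbolicity to statistical stability}
\begin{proof}[Proof of 3) of Theorem \ref{main}]
Rescale time so that the splitting $E\oplus F$ is $1$-dominated for $f$, and extend it continuously to a neighbourhood of $\Lambda$. It is enough to bound the upper limit of the averages of $\varphi$ by $\int\varphi\,d\mu+2\eta$, since we may then replace $\varphi$ by $-\varphi$ and $\eta$ by $\eta/2$. Put
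$$\phi(x)=-\log|\det Df(x)|_{F_x}|,\qquad\bar\varphi=\int_0^1\varphi\circ X^t\,dt-\int\varphi\,d\mu-\eta .$$

\emph{Step 1: negative pressure.} By Ruelle's inequality, $h(\nu)+\int\phi\,d\nu\le0$ for every ergodic measure $\nu$ of the flow on $\Lambda$ which is not carried by an equilibrium. Equality means that $\nu$ is SRB, and then $\nu=\mu$ by f). At an equilibrium the inequality is strict. Hence it holds for all flow-invariant measures, with equality only for $\mu$.

We claim that the topological pressure of $\phi+s\bar\varphi$ for $f|_\Lambda$ is negative for some $s>0$. Otherwise take equilibrium states $\nu_n$ for $s=1/n$. Averaging along the flow changes neither the entropy nor $\int\phi\,d\nu_n$, so $h(\nu_n)+\int\phi\,d\nu_n\le0$. It follows that
$$\int\bar\varphi\,d\nu_n\ge0\qquad\text{and}\qquad h(\nu_n)+\int\phi\,d\nu_n\to0 .$$
By upper semicontinuity of entropy, any limit $\nu$ of the $\nu_n$ has $\int_0^1X^t_*\nu\,dt=\mu$. This gives $\int\bar\varphi\,d\nu=-\eta$, a contradiction. Fix $s$ as claimed, and denote the pressure by $-4\kappa$.

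\emph{Step 2: a volume estimate.} Choose a thin cone field around $F$, a radius $\rho$, a neighbourhood of $\Lambda$ and $\eps$ so that the following hold in this neighbourhood, for every time-one map $g$ of the forced equation.
\begin{itemize}
\item The map $g$ sends tangent vectors in the cone into the cone, and does the same for chords of length at most $2\rho$.
\item If $d(y,z)\le\rho$ and $Q$ is a plane in the cone at $y$, then
$$\big|\log|\det Dg(y)|_Q|+\phi(z)\big|\le\kappa,\qquad s|\bar\varphi(y)-\bar\varphi(z)|\le\kappa .$$
\end{itemize}
By the definition of pressure, there are $N$ and an $(N,\rho/2)$-spanning set $Z\subset\Lambda$ with
$$\sum_{z\in Z}\exp\sum_{j<N}(\phi+s\bar\varphi)(f^jz)\le e^{-3\kappa N}.$$
Decrease $\eps$ and discard a fixed initial time, which preserves sets of zero volume. Then every block of $N$ iterates of a forced orbit $(x_j)$ coming from $U$ stays within $\rho$ of the $f$-orbit of a point of $Z$.

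Let $D$ be a small two-dimensional disc of such initial points whose tangent planes and chords lie in the cone. Let $n$ be a multiple of $N$. Divide $D$ into cells according to the $n/N$ points of $Z$ that the orbit follows. For a given cell, let $z_0,\dots,z_{n-1}$ be the concatenation of their orbit segments.

Two points of the same cell remain $2\rho$-close, so their chord remains in the cone. The image of the cell at time $n-1$ is therefore a Lipschitz graph of diameter at most $2\rho$, and its area is bounded by a constant. Consequently the cell has area at most $C\exp\big(\kappa n+\sum_{j<n}\phi(z_j)\big)$. Summing over the cells,
$$\int_D\exp\Big(s\sum_{j<n}\bar\varphi(x_j)\Big)\le Ce^{2\kappa n}e^{-3\kappa n}=Ce^{-\kappa n}.$$

By the Borel--Cantelli lemma, almost every point of $D$ has $\sum_{j<n}\bar\varphi(x_j)\le0$ for all large multiples $n$ of $N$. By Fubini's theorem the same holds for almost every initial condition. Finally, for small $\eps$, the integral of $\varphi$ along the forced solution over $[j,j+1]$ differs by at most $\eta$ from $\int_0^1\varphi(X^tx_j)\,dt$. This gives the required bound.
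\end{proof}

\end{document}
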